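\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newenvironment{pf}[1][Proof]{\par\noindent #1:}{\qed\par\medskip}

\begin{document}
\title{Atkin-Lehner Twists and Elkies' Conjecture for Almost All Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elkies conjectured that for large $N$ the rational points of $X_0^*(N)$, and
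hence those of every Atkin-Lehner twist of $X_0(N)$, are cusps or CM points.
We prove this unconditionally for all but $O(x/\log x)$ levels $N\le x$. For a
large prime $p$ we show that $X_0^+(p)$ has at most one non-CM rational point
of logarithmic height at least $p^C$. Both results rest on an inequality of
Mumford-Vojta type for the Hecke eigencomponents of the N\'eron-Tate pairing,
which lets quotients of rank one do the work usually done by quotients of rank
zero. The local estimates are collected in an appendix.
\end{abstract}
\maketitle

\section{Introduction}
\noindent Let $W(N)$ be the group of Atkin-Lehner involutions of $X_0(N)$. It
has order $2^{\omega(N)}$, where $\omega(N)$ is the number of primes dividing
$N$. Each continuous homomorphism $\chi:\Gal(\Qb/\Q)\to W(N)$ defines a twist
of $X_0(N)$, whose rational points are the $P\in X_0(N)(\Qb)$ with
$\sigma P=\chi(\sigma)P$ for all $\sigma$. The simplest examples are the
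twists $C(N,m)$ by $w_N$ and $\Q(\sqrt m)$. Shih \cite{Shih} constructed
$PSL_2(\F_p)$-coverings of some of these curves, and Serre
\cite[\S 5.4]{Serre} and Clark \cite{Clark} obtained Galois groups over $\Q$
by specializing them. This leads to the question of which Atkin-Lehner twists
have rational points \cite{Ellenberg}, \cite{Clark}. Local points were studied
in \cite{Clark} and \cite{Ozman}.

There is a conjectural global answer. Call a point \emph{special} if it is a
cusp or a CM point. The group $W(N)$ acts freely on non-special points, so the
non-special rational points of $X_0^*(N)=X_0(N)/W(N)$ are exactly the images
of those on the twists. They parameterize $\Q$-curves, that is, non-CM
elliptic curves isogenous to all their Galois conjugates. Call $N$
\emph{exceptional} if such a point exists. Elkies \cite{Elkies} conjectured
that only finitely many $N$ are exceptional.

The uniform results in this direction descend from Mazur's method
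\cite{Mazur}. Momose \cite{Momose} treated $X_0^+(N)=X_0(N)/w_N$ for many
composite $N$. Bilu, Parent and Rebolledo \cite{BPR} proved the conjecture for
$N=p^k$ with $k>1$. Hashimoto, Keller and Le Fourn \cite{HKL} proved an
integrality theorem for $X_0^*(N)$ with $N$ not squarefree. All of these need
a quotient of the Jacobian of rank zero, as do Parent's height bounds for
quadratic points \cite{Parent}. For squarefree $N$, every eigenform occurring
in the Jacobian of $X_0^*(N)$ has odd analytic rank, so no such quotient is
expected. Here the work has proceeded level by level (see \cite{ADK},
\cite{AHS}), and we know of no result covering a positive proportion of the
squarefree levels.

\medskip
In this paper we prove the conjecture for almost all $N$.

\begin{thm}\label{density}
The number of exceptional $N\le x$ is $O(x/\log x)$.
\end{thm}

\noindent The twisting fields here have unbounded degree, so we need
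information about points whose degree grows with the level. For a noncuspidal
point $P$, let $E_P$ be the underlying elliptic curve over $\Qb$. The
\emph{height} $h(P)$ is the absolute logarithmic Weil height of $j(E_P)$, and
the \emph{degree} of $P$ is $[\Q(P):\Q]$.

\begin{thm}\label{oneclass}
There is an absolute constant $C$ with the following property. Let $p>C$ be
prime, and let $P,Q$ be non-special points of $X_0(p)$ of degree at most
$p^{1/30}$ and height at least $p^C$. Then:\\
a) $E_Q$ is isogenous to a Galois conjugate of $E_P$.\\
b) $E_P$ has a cyclic isogeny of degree divisible by $p$ to one of its Galois
conjugates.
\end{thm}

\noindent The method also applies to prime levels, about which Theorem
\ref{density} says nothing. Define the height of a point of $X_0^+(p)$ to be
the larger height of its two lifts.

\begin{thm}\label{prime}
There is an absolute constant $C$ such that, for every prime $p>C$, the curve
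$X_0^+(p)$ has at most one non-special rational point of height at least
$p^C$. In particular, at most one of the quadratic twists $C(p,m)$ has such a
point.
\end{thm}

\noindent The idea is as follows. Mumford \cite{Mumford} and Vojta
\cite{Vojta} showed that points of large height on a curve cannot make a small
angle in the Jacobian. We show that two non-isogenous points of large height
on $X_0(p)$ are nearly orthogonal in almost every Hecke eigenspace. But a
positive proportion of the eigenspaces of $J_0(p)(\Q)\otimes\R$ are lines, and
two nonzero vectors on a line are parallel. Eigenforms of rank one were used
earlier, through quadratic Chabauty, by Dogra and Le Fourn \cite{DLF}.

Throughout, $p$ is a sufficiently large prime and implied constants are
absolute.

\section{Analysis of Vojta's Method}
\noindent In this section $M=pm$ with $1\le m<p$, and $X=X_0(M)$ has genus $g$
and Jacobian $J$. We identify a point $P$ with the class of $(P)-(\infty)$ in
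$J(\Qb)\otimes\R$. By the Manin-Drinfeld theorem, all cusps become zero. Let
$\ip{\ ,\ }$ be the N\'eron-Tate pairing, normalized so that $|x|^2=\ip{x,x}$
is the canonical height for $\Theta+[-1]^*\Theta$. It is Galois invariant. For
a finite morphism $\pi$ of curves, $\pi_*$ and $\pi^*$ are adjoint, so
$|\pi_*x|^2\le(\deg\pi)|x|^2$.

By a \emph{form} on $J$ or $J^2$ we mean the canonical height of a symmetric
$\Q$-line bundle defined over $\Q$. Thus $q(x)=\ip{x,\gamma x}$, with $\gamma$
a self-adjoint element of the endomorphism algebra. We write $q\le q'$ if the
bundle of $q'-q$ is nef. For a form $q$ on $J$, the degree of its bundle on
$X$ is $\deg q=\Tr(\gamma\,|\,H_1(J,\Q))$. In particular $|x|^2$ has degree
$2g$.

Fix a positive rational number $\rho$, and put
\[\rho'=\rho+\rho^{-1},\qquad H(x,y)=\rho|x|^2+\rho^{-1}|y|^2.\]
Let $q$ be a form on $J^2$ with $-H\le q\le H$. Write $H$ and $V$ for the
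$\Q$-line bundles on $X^2$ given by $H$ and $q$, and $\overline H,\overline V$
for the same bundles with their canonical adelic metrics. The letters $n,n'$
denote sufficiently divisible positive integers. For a place $v$ of a number
field $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$. The following estimates are proved in
the Appendix.

\begin{lemma}\label{local}
There is a number $\Lambda$ with $1\le\Lambda\le p^{O(1)}$ such that:\\
a) Infinitely many $P\in X(\Qb)$ satisfy $|P|^2\le\Lambda$.\\
b) $h(P)\le\Lambda(|P|^2+1)$ for every noncuspidal $P$.\\
c) For non-special $P\in X(K)$ there are radii $R_v(P)\in(0,1]$, almost all
equal to $1$, with
\[\sum_v n_v\log R_v(P)^{-1}\le\Lambda(|P|^2+1),\]
such that $t_P=j-j(P)$ maps a $v$-adic analytic neighborhood $D_v(P)$ of $P$
isomorphically onto the open disk of radius $R_v(P)$.\\
d) For non-special $P,Q\in X(K)$, on any closed polydisk about $(P,Q)$ in
$D_v(P)\times D_v(Q)$ the bundle $nV$ has a nowhere vanishing analytic section
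$e$ such that $\log\|e\|_v$ is constant if $v$ is finite, and is $O(n\rho')$
if $v$ is infinite.
\end{lemma}

\noindent We use two general theorems. The first is Yuan's inequality
\cite[Thm.~2.2]{Yuan}: if $\mathcal A,\mathcal B$ are ample hermitian line
bundles on an arithmetic variety of absolute dimension $3$, then
\begin{equation}\label{yuan}
\chi_{\sup}(n(\mathcal A-\mathcal B))\ge
(\mathcal A^3-3\mathcal A^2\mathcal B)\,n^3/6+o(n^3).
\end{equation}
Here $\chi_{\sup}$ is the logarithm of the volume of the unit ball of the
supremum norm divided by the covolume of the lattice of integral sections. The
second is Zhang's inequality \cite[Thm.~1.10]{Zhang}: let $L$ be ample on a
variety of dimension $k$, with a semipositive adelic metric whose height
function is nonnegative. Then the essential minimum $e(\overline L)$ of the
height satisfies
\begin{equation}\label{zhang}
\frac{\overline L^{k+1}}{(k+1)L^k}\le e(\overline L)\le
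\frac{\overline L^{k+1}}{L^k}.
\end{equation}

\begin{prop}\label{vojta}
Let $0<\eta\le1$ and suppose that $\vol(V)\ge\eta$. If $P,Q$ are non-special
and $(P,Q)$ is outside the stable base locus of $V$, then
\[q(P,Q)\ge-\eta H(P,Q)-(p/\eta)^{O(1)}\rho'.\]
\end{prop}

\noindent Remark: As in \cite{Vojta}, we look for a section of small norm and
small index at $(P,Q)$. In place of Dyson's lemma we compare the filtrations
by norm and by index, in the spirit of \cite{BC}. This imposes no condition on
$\rho$, or on the degrees of $P$ and $Q$.

\medskip
\begin{pf}
\emph{Step 1: successive minima.} By Lemma \ref{local}a), the points with
$H\le\Lambda\rho'$ are Zariski dense in $X^2$. Since $H^2=8g^2$, inequality
\eqref{zhang} gives $\overline H^3\le24g^2\Lambda\rho'$. Put
$\overline A=2\overline H+\overline V$ and $\overline B=2\overline H$. These
are nef adelic bundles, as is $3\overline H-\overline A$, so
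\[\overline A^3-3\overline A^2\overline B\ge-54\overline H^3.\]

The bundles $A$ and $B$ come from ample bundles on $J^2$. By Tate's limiting
process, their metrics are uniform limits of those of ample hermitian models.
Choose such models $\mathcal A,\mathcal B$ on a common model of $X^2$ over
$\Z$, so close that the intersection number above changes by at most $1$, and
that the logarithms of the metrics on $V$ change by at most $1$ in supremum
norm, summed over all places.

Let $r=h^0(nV)$. As $H-V$ is nef, $r\ll g^2n^2$ for large $n$. Let
$s_1,\dots,s_r$ be independent integral sections of
$n(\mathcal A-\mathcal B)$ realizing the successive minima
$\lambda_1\le\dots\le\lambda_r$ of the supremum norm. For large $n$,
\begin{equation}\label{minima}
\sum_i\log\lambda_i\le O(g^2\Lambda\rho'n^3),\qquad
\log\lambda_i\ge-(\Lambda\rho'+1)n.
\end{equation}
The first bound follows from \eqref{yuan} and Minkowski's second theorem. The
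second is the product formula at a point where $s_i\ne0$ and
$q\le H\le\Lambda\rho'$.

\emph{Step 2: a section of small index.} Let $P,Q\in X(K)$. Expand a nonzero
section $s$ of $nV$ over $K$, in a local trivialization, as
$\sum c_{ab}t_P^at_Q^b$, and define
\[\nu(s)=\min\{a/\rho+b\rho:\ c_{ab}\ne0\}.\]
The degree of $V$ is at most $2g\rho$ on $X\times\{Q\}$ and at most $2g/\rho$
on $\{P\}\times X$. Hence $s$ vanishes along $\{P\}\times X$ to some order
$a\le2g\rho n$, and the rest of its divisor meets this fiber at $(P,Q)$ with
multiplicity $b\le2gn/\rho$. So always $\nu(s)\le4gn$.

Put $\theta=\eta/\Lambda$, and choose $n'\le\theta n/4g$ with
$n'\sim\theta n/4g$. By hypothesis $(n-n')V$ has a section $s_0$ not vanishing
at $(P,Q)$. Every nonzero element of $s_0H^0(n'V)$ has $\nu\le\theta n$.
Therefore the subspace $\{\nu>\theta n\}$ of $H^0(nV)\otimes K$ has
codimension at least
\[k=h^0(n'V)\gg\eta\theta^2n^2/g^2.\]
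So one of $s_1,\dots,s_{r-k+1}$, call it $s$, has $\nu(s)\le\theta n$. By
\eqref{minima},
\[k\log\lambda_{r-k+1}\le\sum_{i>r-k}\log\lambda_i\le O(g^2\Lambda\rho'n^3).\]
Returning to the canonical metrics, we obtain
\[\sum_vn_v\log\sup\|s\|_v\le(p/\eta)^{O(1)}\rho'n.\]

\emph{Step 3: the product formula.} Choose $(a,b)$ attaining $\nu(s)$, so that
$a\le\theta\rho n$ and $b\le\theta n/\rho$. By minimality, $c_{ab}$ defines a
nonzero vector $c$ in the fiber of $nV$ at $(P,Q)$, independent of the
trivialization. Cauchy's inequality in the trivializations of Lemma
\ref{local}d) gives
\[\log\|c\|_v\le\log\sup\|s\|_v+a\log R_v(P)^{-1}+b\log R_v(Q)^{-1},\]
with an additional $O(n\rho')$ at infinite places. Since
$\sum n_v\log\|c\|_v=-nq(P,Q)$, Lemma \ref{local}c) yields
\[-q(P,Q)\le(p/\eta)^{O(1)}\rho'+\theta\Lambda\,(H(P,Q)+\rho'),\]
which is the assertion.
\end{pf}

\noindent In particular we get a polynomial version of the height comparison
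that underlies the method of Manin and Demjanenko.

\begin{cor}\label{curve}
Let $q$ be a real linear combination of forms on $J$ with
$-|x|^2\le q\le|x|^2$. For non-special $P$ and $0<\eta\le1$,
\[\Bigl|q(P)-\frac{\deg q}{2g}|P|^2\Bigr|\le\eta|P|^2+(p/\eta)^{O(1)}.\]
\end{cor}

\begin{pf}
By continuity we may take $q$ and $\eta$ rational. The form
$q_0=q+(\frac\eta2-\frac{\deg q}{2g})|x|^2$ has degree $g\eta$ and lies
between $\pm3|x|^2$. So $(q_0(x)+q_0(y))/3$ gives an ample bundle on $X^2$ of
volume at least $\eta^2/6$. Apply Proposition \ref{vojta} at $(P,P)$, with
$\rho=1$ and with $\eta^2/6$ for $\eta$. We get
$q_0(P)\ge-\frac12\eta^2|P|^2-(p/\eta)^{O(1)}$, which gives one of the two
inequalities. For the other, replace $q$ by $-q$.
\end{pf}

\section{Angles in the Hecke Eigenspaces}
\noindent From now on $X=X_0(p)$ and $w=w_p$, and $f$ runs over the
$g\sim p/12$ normalized newforms of weight $2$ and level $p$. By Ribet
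\cite{Ribet}, $\End(J_\C)\otimes\Q$ is the Hecke algebra. Thus
$\End(J_\C)\otimes\R=\prod_f\R$. We write its elements as $\gamma=(\gamma_f)$
and put $\|\gamma\|^2=\sum\gamma_f^2$. The idempotents $e_f$ are self-adjoint
and commute with Galois. For $|P|,|Q|\ne0$ set
\[\ip{P,Q}_f=\ip{P,e_fQ},\qquad \kappa_f(P,Q)=\frac{g\ip{P,Q}_f}{|P||Q|}.\]

Let $D=m$ or $D=pm$, with $p\nmid m$. Let $Z_D\subset X^2$ be the
correspondence given by cyclic $m$-isogenies, composed with $w$ if $p\mid D$.
Its degree is $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$. Let
$\psi(m)\varphi_f(D)$ be its eigenvalue on $f$. Then $\varphi_f$ is
multiplicative, and $\varphi_f(p)=\epsilon_f=\pm1$ is the eigenvalue of $w$.
For a prime $\ell\ne p$ we have $a_\ell(f)=2\sqrt\ell\cos\alpha$ with $\alpha$
real, and
\[\varphi_f(\ell^k)=\ell^{-k/2}\Bigl(\cos k\alpha+
\frac{\ell-1}{\ell+1}\sin k\alpha\cot\alpha\Bigr).\]
It follows that
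\begin{equation}\label{weil}
|\varphi_f(D)|\ll m^{-1/4},\qquad\text{and}\qquad
|\varphi_f(D)|\le\tfrac{2\sqrt2}3<\tfrac{17}{18}\ \text{ if }m>1.
\end{equation}
We call $Z_D$ \emph{short} if $m<p$. A pair of non-special points lies on at
most one $Z_D$, because $D$ is the least degree of an isogeny between the two
curves.

\begin{thm}\label{angles}
There is an absolute constant $C_0$ such that, for all non-special
$P,Q\in X(\Qb)$ with $|P|^2,|Q|^2\ge p^{C_0}$:\\
a) If $(P,Q)$ lies on no short $Z_D$, then $\sum_f\kappa_f(P,Q)^2\le121$.\\
b) If $(P,Q)$ lies on a short $Z_D$, then $\kappa_f(P,Q)=\varphi_f(D)+O(1/p)$
for every $f$.
\end{thm}

\noindent Taking $D=1$ shows that $\kappa_f(P,Q)$ is very nearly the cosine of
the angle between $e_fP$ and $e_fQ$. To prove the theorem we must control the
base locus in Proposition \ref{vojta}. The next proof begins with a device
familiar from the study of automorphisms of modular curves \cite{KM}.

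\begin{lemma}\label{hecke}
Let $Z\subset X_\C^2$ be an irreducible curve which is not a fiber of either
projection. If its degree $z$ over the first factor is at most $p/700$, then
$Z$ is a short $Z_D$.
\end{lemma}

\begin{pf}
Regard $Z$ and $T=Z_2$ as operators on divisors. They commute on $J$, so for
any points $x,x'$,
\[ZT(x)+TZ(x')\sim TZ(x)+ZT(x').\]
Both sides are effective of degree $6z$. This is less than the gonality of
$X$, which is at least $7(p+1)/800$ by \cite{Abramovich}. So the two sides are
equal. Given $x'$, choose $x$ such that $ZT(x)$ and $TZ(x)$ avoid the supports
of $ZT(x')$ and $TZ(x')$. We find $ZT(x')=TZ(x')$. Thus $Z$ and $T$ commute on
divisors.

Since $T(\infty)=3(\infty)$, the support of $Z(\infty)$ is a finite $T$-stable
set. It consists of cusps, because the $T$-orbit of a point $\tau$ of the
upper half plane contains every $2^k\tau$. After composing $Z$ with $w$ if
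necessary, we may assume that $(\infty,\infty)\in Z$.

By Puiseux's theorem, the branches of $Z$ at $(\infty,\infty)$ are given for
large $\operatorname{Im}\tau$ by the graphs of functions
\[\beta(\tau)=a\tau+b+\sum_{u>0}c_ue^{2\pi iu\tau},\]
where $a$ is a positive rational and the $u$ are rationals of bounded
denominator. The set $\mathcal S$ of all such $\beta$ is finite modulo
addition of integers. The remaining points of $Z(\tau)$, and their images
under $T$, are near the cusp $0$.

Choose $\beta\in\mathcal S$ with $a$ maximal. As $\beta(2\tau)$ lies in
$ZT(\tau)=TZ(\tau)$, it equals $2\beta_1(\tau)$ or $\beta_1(\tau)/2$ modulo
$\Z$, for some $\beta_1\in\mathcal S$. Maximality excludes the second case,
and in the first case $\beta_1$ has the same $a$. Iterating, we find integers
$l_k$ with
\[2^{-k}\bigl(\beta(2^k\tau)+l_k\bigr)\in\mathcal S\qquad(k\ge0).\]
Two of these functions differ by an integer. Comparing their lowest
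frequencies shows that all $c_u$ vanish, and comparing constant terms shows
that $b\in\Q$.

So $Z$ is the modular correspondence of an element $\delta\in GL_2^+(\Q)$. By
strong approximation, its degree
$z=[\Gamma_0(p):\Gamma_0(p)\cap\delta^{-1}\Gamma_0(p)\delta]$ is a product of
local indices. The index at $p$ is the size of the orbit, under the Iwahori
subgroup, of an oriented edge in the tree of $PGL_2(\Q_p)$. This is at least
$p$ unless the edge is the standard one or its reverse. As $z<p$, we conclude
that $Z=Z_m$ or $Z_{pm}$, with $m\le\psi(m)=z$.
\end{pf}

\noindent A numerical class on $X^2$ is a triple $(z_1,z_2,\gamma)$,
consisting of its degrees on the fibers of the two projections and the
endomorphism of $J$ that it induces. The intersection pairing is
\[(z_1,z_2,\gamma)\cdot(z_1',z_2',\gamma')
=z_1z_2'+z_2z_1'-2\sum_f\gamma_f\gamma_f'.\]

\begin{lemma}\label{base}
Let $V$ be a $\Q$-line bundle of class $(v_1,v_2,c)$, with $v_1,v_2>0$ and
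$v_1v_2\ge100\|c\|^2$. Then $\vol(V)\ge v_1v_2$, and the stable base locus of
$V$ is contained in the union of the short $Z_D$.
\end{lemma}

\begin{pf}
We have $V^2\ge1.98\,v_1v_2$ and $v_1+v_2>0$, so $V$ is big. Let $V_+$, of
class $(u_1,u_2,c')$, be the nef part of its Zariski decomposition. Then
$0\le u_i\le v_i$ and $\vol(V)=V_+^2\ge V^2$. Hence $u_1,u_2>0$ and
$u_1u_2-\|c'\|^2\ge0.99\,u_1u_2$, that is, $u_1u_2\ge100\|c'\|^2$.

The stable base locus lies in the augmented base locus, which is the union of
the irreducible curves $Z$ with $V_+\cdot Z=0$ \cite[Ex.~1.11]{ELMNP}. Such a
$Z$ is not a fiber. If its class is $(z_1,z_2,\gamma)$, then
\[2\sqrt{u_1u_2z_1z_2}\le u_1z_2+u_2z_1\le2\|c'\|\|\gamma\|,\]
so $\|\gamma\|^2\ge100z_1z_2$. On the other hand, as in Vojta's ampleness
argument, the adjunction and Riemann-Hurwitz formulas give
\[Z^2+(2g-2)(z_1+z_2)\ge(2g-2)\max(z_1,z_2).\]
This says that $\|\gamma\|^2\le z_1z_2+(g-1)\min(z_1,z_2)$. Therefore
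$\max(z_1,z_2)\le(g-1)/99<p/700$, and Lemma \ref{hecke} applies.
\end{pf}

\begin{pf}[Proof of Theorem \ref{angles}]
a) Let $c\in\End(J)\otimes\Q$ with $\|c\|\le1$, and let $\rho>0$ be rational.
The form $q=\frac5gH-\ip{x,cy}$ lies between $\pm H$, and its class on $X^2$
is $(10/\rho,10\rho,c)$. By Lemma \ref{base} we may apply Proposition
\ref{vojta} with $\eta=1/(10g)$, and we get
\[g\ip{P,cQ}\le5.1\,H(P,Q)+p^{O(1)}\rho'.\]
By continuity this holds for real $c$ and $\rho$. Take $\rho=|Q|/|P|$ and
divide by $|P||Q|$. If $C_0$ is large enough, then
\[\sum_fc_f\kappa_f(P,Q)\le10.2+p^{O(1)}\bigl(|P|^{-2}+|Q|^{-2}\bigr)\le11.\]
As $c$ is an arbitrary vector of norm at most $1$, this proves a).

b) The curve $Z_D$ is the image of $X'=X_0(pm)$ under two maps
$\pi_1,\pi_2:X'\to X$ of degree $\psi=\psi(m)$ which take cusps to cusps. Let
$g'\le p^3$ be the genus of $X'$, and let $P'\in X'$ map to $(P,Q)$. On the
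Jacobian of $X'$ consider
\[|\pi_{1*}x|^2,\qquad|\pi_{2*}x|^2,\qquad\ip{\pi_{1*}x,\pi_{2*}x}_f.\]
These lie between $\pm\psi|x|^2$. Their degrees are $2g\psi$, $2g\psi$ and
$\Tr(e_f\pi_{2*}\pi_1^*)=2\psi\varphi_f(D)$. Put $t=\psi|P'|^2/g'$, so that
$t\ge|P|^2/g'\ge p^{C_0-3}$. For large $C_0$, Corollary \ref{curve} with
$\eta=p^{-4}$ shows that $|P|^2$, $|Q|^2$ and $\ip{P,Q}_f$ are respectively
$gt$, $gt$ and $\varphi_f(D)t$, up to errors $O(t/p)$. This gives b).
\end{pf}

\section{Rational Points}
\noindent We need two arithmetic results.

\medskip
\noindent\emph{Ranks.} There are $\gg g$ newforms $f$ for which $L(f,s)$ has a
simple zero at $s=1$, and $\gg g$ for which $L(f,1)\ne0$ \cite{VanderKam},
\cite{KMV}. These have $\epsilon_f=1$ and $\epsilon_f=-1$ respectively. By
\cite{GZ} and \cite{KL}, the space $e_f(J(\Q)\otimes\R)$ has dimension $1$ in
the first case and $0$ in the second. We say that $f$ has rank one, or rank
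zero.

\medskip
\noindent\emph{Isogenies.} Let $E,E'$ be elliptic curves over a number field
of degree $d$ which are isogenous over $\Qb$, and let $h$ be the height of
$j(E)$. By the theorem of Masser and W\"ustholz, in the form of
\cite[Thm.~1.4]{GR}, they are joined by an isogeny of degree
\begin{equation}\label{isogeny}
\ll d^2(h+\log d+1)^2.
\end{equation}
Recall also that the stable Faltings height of $E$ is $h/12+O(\log(2+h))$, and
that an isogeny of degree $D$ changes it by at most $\frac12\log D$.

\medskip
\begin{pf}[Proof of Theorem \ref{prime}]
Let $P,Q\in X$ be non-special lifts of rational points of $X_0^+(p)$, of
height at least $p^C$. For large $C$, Lemma \ref{local}b) allows us to use
Theorem \ref{angles}. If $f$ has rank one, then $e_fP=\frac12e_f(P+wP)$ lies
on the line $e_f(J(\Q)\otimes\R)$, and so does $e_fQ$. Hence
\[\kappa_f(P,Q)^2=\kappa_f(P,P)\,\kappa_f(Q,Q)=1+O(1/p).\]
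There are $\gg g$ such $f$, so $(P,Q)$ lies on a short $Z_D$, and
$|\varphi_f(D)|=1+O(1/p)$. By \eqref{weil}, $D=1$ or $p$. Thus $Q=P$ or
$Q=wP$.
\end{pf}

\noindent For points of higher degree we use $\Tr P\in J(\Q)\otimes\R$, the
sum of the Galois conjugates of $P$. We must rule out cancellation in this
sum. To do so we first move $P$ within its isogeny class, following Elkies
\cite{Elkies}.

For non-special $P$, let $\OO(P)$ be the set of $Q$ with $(P,Q)\in Z_m$ for
some $m$ prime to $p$. It is the restricted product, over the primes
$\ell\ne p$, of the vertex sets of the $\ell$-isogeny trees. Let $G$ be the
group of all $\sigma\in\Gal(\Qb/\Q)$ with $\sigma P\in\OO(P)\sqcup w\OO(P)$.
It acts on $\OO(P)$, through $\sigma$ or $w\sigma$ as appropriate. The action
preserves degrees of isogenies, so $G$ acts on each tree. Call $P$
\emph{central} if its $G$-orbit in every tree is a single vertex or the two
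ends of an edge.

There is always a central $P'\in\OO(P)$ with $\Q(P')\subset\Q(P)$. Indeed, in
each tree the finite orbit of $P$ has a $G$-stable center, which is a vertex
or an edge, and which for almost all $\ell$ is the vertex of $P$. Take for the
$\ell$-component of $P'$ this vertex, or one end of this edge. An automorphism
fixing $P$ cannot exchange the ends of an edge, since their distances from $P$
differ. So it fixes $P'$.

\begin{lemma}\label{trace}
Let $P$ be central, of degree $d\le p^{1/30}$, with $|P|^2\ge p^{C_0}$. Then
\[\ip{\Tr P,\Tr P}_f\ge\frac{|P|^2}{2gd^4}\]
for all but $O(p^{9/10})$ of the $f$ with $\epsilon_f=1$. If no conjugate of
$P$ lies in $w\OO(P)$, the same is true for $\epsilon_f=-1$.
\end{lemma}

\begin{pf}
Let $P_1,\dots,P_d$ be the conjugates of $P$. By Galois invariance,
\[\frac{g\ip{\Tr P,\Tr P}_f}{d|P|^2}=K_f,\qquad\text{where }
K_f=\sum_i\kappa_f(P,P_i).\]
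Put $\varphi_{f,i}=\varphi_f(D)$ if $(P,P_i)\in Z_D$, and $\varphi_{f,i}=0$ if
there is no such $D$. Then
$\sum_f(\kappa_f(P,P_i)-\varphi_{f,i})^2\ll p^{1/2}$. This follows from
Theorem \ref{angles}b) if $(P,P_i)$ lies on a short $Z_D$, and from Theorem
\ref{angles}a) and \eqref{weil} otherwise. With $S_f=\sum_i\varphi_{f,i}$ we
obtain
\begin{equation}\label{variance}
\sum_f(K_f-S_f)^2\ll d^2p^{1/2}.
\end{equation}

We claim that $S_f\ge d^{-5}$ for the $f$ under consideration. Recording which
edges are reversed gives a homomorphism $G\to\bigoplus_{\ell\ne p}\Z/2\Z$. Its
image $U$ has order $2^k\le d$. Under either hypothesis of the lemma, $S_f$ is
once or twice
\[S=\sum_{u\in U}\ \prod_{\ell:\,u_\ell\ne0}\varphi_f(\ell).\]
For each $\ell$, consider the $U\times U$ matrix with entry $1$ where
$u_\ell=u'_\ell$ and $\varphi_f(\ell)$ elsewhere. It is positive semidefinite.
Choose $k$ primes on whose coordinates $U$ projects isomorphically. Let $A$ be
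the entrywise product of the matrices for these primes, and $B$ that for all
other primes.

By Schur's product theorem $B$ is positive semidefinite, and its trace is
$2^k$. The matrix $A$ is a tensor product of $k$ matrices of size $2$ with
eigenvalues $1\pm\varphi_f(\ell)$. By \eqref{weil}, its eigenvalues are at
least $18^{-k}$. Therefore
\[2^kS=\sum_{u,u'}A_{uu'}B_{uu'}=\Tr(AB)\ge18^{-k}2^k,\]
and $S\ge18^{-k}\ge d^{-5}$, as claimed. By \eqref{variance}, we have
$K_f\ge\frac12d^{-5}$ with $O(d^{12}p^{1/2})=O(p^{9/10})$ exceptions.
\end{pf}

\begin{pf}[Proof of Theorem \ref{oneclass}]
Replace $P$ and $Q$ by central points as above. This does not increase their
degrees or affect either conclusion. By \eqref{isogeny}, a height $h\ge p^C$
changes by $O(\log h)$. So for large $C$, Lemma \ref{local}b) gives
$|P|^2,|Q|^2\ge p^{C_0}$.

a) Put $d=p^{1/30}$ and
\[y_f=\frac{g\ip{\Tr P,\Tr Q}_f}{|P||Q|}=\sum_{i,k}\kappa_f(P_i,Q_k),\]
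where $P_i$ and $Q_k$ run over the conjugates. If $f$ has rank one, then
$e_f\Tr P$ and $e_f\Tr Q$ lie on a line. By Lemma \ref{trace},
$|y_f|\ge\frac12d^{-4}$ for $\gg g$ such $f$, and so $\sum y_f^2\gg gd^{-8}$.
Suppose that a) fails. Then no $(P_i,Q_k)$ lies on a $Z_D$, and Theorem
\ref{angles}a) gives $\sum y_f^2\le121d^4$. Thus $g\ll d^{12}=p^{2/5}$, which
is false for large $p$.

b) We have $e_f\Tr P=0$ for the $\gg g$ newforms of rank zero. By Lemma
\ref{trace}, some conjugate of $P$ lies in $w\OO(P)$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{density}]
If $Nk^2$ is exceptional then so is $N$, by means of the map
$X_0^*(Nk^2)\to X_0^*(N)$ of \cite{Elkies} (see also \cite[\S2]{HKL}). Summing
over $k$, we see that it suffices to count squarefree $N$. We may discard the
$N\le\sqrt x$. Since $\sum_{N\le x}2^{\omega(N)}\ll x\log x$, we may also
discard those with $2^{\omega(N)}>(\log x)^4$. Let $C$ be as in Theorem
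\ref{oneclass}, put $\delta=\min(\frac1{5C},\frac1{240})$, and call a prime
$p\mid N$ \emph{medium} if
\[\max(C,2^{30\omega(N)})<p\le x^\delta.\]

\emph{Levels without a medium prime.} Write $N=ab$, where $b$ is the product of
the prime factors exceeding $x^\delta$. Then $\omega(b)\le1/\delta$, so all
prime factors of $a$ are at most $B\,2^{30\omega(a)}$, with $B$ absolute. As
$\omega(a)\ll\log\log x$, we have $a=x^{o(1)}$. For given $a$, Brun's sieve
leaves $O(x/(a\log x))$ choices for $b$. Moreover, by Mertens' theorem,
\[\sum_a\frac1a\le\sum_{k\ge0}\frac1{k!}
\Bigl(\sum_{\ell\le B2^{30k}}\frac1\ell\Bigr)^k
\le\sum_{k\ge0}\frac{(\log(k+1)+O(1))^k}{k!}<\infty.\]
So there are $O(x/\log x)$ such levels.

\emph{Levels with a medium prime.} Fix $p\le x^\delta$, and let $\mathcal N$
be the set of remaining exceptional $N\le x$ for which $p$ is medium. We shall
show, uniformly in $p$, that
\begin{equation}\label{count}
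\#\mathcal N\le x^{1-1/120+o(1)}.
\end{equation}
Summing over $p$ then finishes the proof.

For each $N\in\mathcal N$, lift a non-special rational point of $X_0^*(N)$ to
a point $(E_N,C_N)$ of $X_0(N)$, with field of definition $K_N$. The
conjugates of $E_N$ are among the curves $E_N/C_N[D]$ with $D\mid N$, and
\[[K_N:\Q]\le2^{\omega(N)}\le\min\bigl(p^{1/30},(\log x)^4\bigr).\]
The least degree of an isogeny $E_N\to E_N/C_N$ is $N>\sqrt x$. By
\eqref{isogeny}, $h(j(E_N))\ge x^{1/5}\ge p^C$ for large $x$. Thus Theorem
\ref{oneclass}a) applies to the images of these points in $X_0(p)$. Since each
$E_N$ is isogenous to its conjugates, \emph{all the $E_N$ are isogenous}.

Fix $N_1\in\mathcal N$, and write $E=E_{N_1}$ and $K=K_{N_1}$. For every prime
$\ell$, the group $\Gal(\Qb/\Q)$ acts on the $\ell$-tree of the isogeny class
of $E$. If $\ell$ divides some $N\in\mathcal N$, the curves $E_N/C_N[D]$
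project to a Galois-stable edge of this tree. The group $\Gal(\Qb/K)$ fixes
the vertex of $E$, hence both ends of this edge, hence some neighbor of $E$.
So if $L$ is the product of all primes dividing members of $\mathcal N$, then
$E$ underlies a $K$-rational point of $X_0(L)$.

If $h(j(E))\le x^C$, then $L\le x^{O(1)}$ by \eqref{isogeny}. So $L$ has
$x^{o(1)}$ divisors, and \eqref{count} holds.

If $h(j(E))>x^C$, let $\ell>(\log x)^{120}$ be a prime factor of $L$. As
$\ell\le x$, the curve $E$ underlies a point of $X_0(\ell)$ of degree at most
$\ell^{1/30}$ and height at least $\ell^C$. By Theorem \ref{oneclass}b),
$\ell$ divides the degree of a cyclic isogeny from $E$ to a conjugate, so
$\ell\mid N_1$. Thus every $N\in\mathcal N$ is a divisor of $N_1$ times an
integer with no prime factor above $(\log x)^{120}$. By Rankin's bound there
are at most $x^{1-1/120+o(1)}$ integers of the latter kind up to $x$, and
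\eqref{count} holds again.
\end{pf}

\section{Some Remarks}
\noindent We have not proved Elkies' conjecture in full. Like other arguments
of Thue-Siegel type, ours plays one hypothetical point against another, so it
does not rule out any specified level. Lowering the order of magnitude in
Theorem \ref{density} would require treating almost all prime levels. There
\eqref{isogeny} gives only $h(P)\gg\sqrt p$, and we have nothing to say about
heights between $\sqrt p$ and $p^C$.

A proof of Vojta's conjecture and the strong Bombieri-Lang conjecture has very
recently been announced \cite{OpenAI}. We make no use of it. These conjectures
concern points of bounded degree on a fixed variety. One should expect them to
give more than Theorem \ref{prime}, and more generally to apply to levels with
a bounded number of prime factors. Such levels have density zero, and we do
not see how to deduce Theorem \ref{density} or Theorem \ref{oneclass} from
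them.

\section*{Appendix: Local Estimates on $X_0(M)$}
\noindent We prove Lemma \ref{local}, in the notation of Section 2. Arakelov
intersection numbers are taken on semistable minimal regular models and
divided by the degree of the base field, and $\omega$ now denotes the Arakelov
dualizing sheaf. We use the following facts from \cite{Faltings}. First,
$\omega^2\ge0$, and $-P^2=\omega\cdot P\ge0$ for every point $P$. Second, if
$D$ has degree zero and $\Phi$ is a vertical divisor with $D+\Phi$ orthogonal
to all fiber components, then
\begin{equation}\label{hodge}
|D|^2=-D^2+\Phi^2\le-D^2.
\end{equation}

\begin{pf}[Proof of a)]
Let $g'$ be the genus of $X'=X_0(4M)$. The function $j/1728$ is a Belyi map on
$X'$ of degree at most $p^3$. Javanpeykar \cite[Thm.~1.1.1]{Javanpeykar}
bounds $\omega^2$ by a fixed polynomial in the Belyi degree, so
$\omega^2\le p^{O(1)}$. By \eqref{zhang}, infinitely many $P\in X'(\Qb)$ have
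$\omega\cdot P\le p^{O(1)}$. Since $X'$ has no elliptic points, a multiple of
its canonical class is supported at the cusps. Hence \eqref{hodge} gives
\[(2g'-2)^2|P|^2\le-\bigl((2g'-2)P-\omega\bigr)^2
\le4g'(g'-1)\,\omega\cdot P.\]
Now push these points forward to $X$.
\end{pf}

\begin{pf}[Proof of b)]
Sharper comparisons of this kind are given in \cite[\S4]{Parent}. Pushing
forward, we may assume $M=p$. Let $\mu$ be the Arakelov measure on $X(\C)$ and
$\gr$ its Green function, which tends to $-\infty$ on the diagonal. We have
$\sup\gr\le p^{O(1)}$ by \cite{Bruin} or \cite{Javanpeykar}.

The Fourier expansions of cusp forms show that, at either cusp, the $\mu$-mass
above height $Y\ge1$ is at most $e^{-4\pi(Y-1)/p}$. So
$\int\log^+|j|\,\mu\ll p$. The polar divisor of $j$ is
$D_\infty=(\infty)+p(0)$, and for $a\in\C$,
\[\log|j(x)-a|=\gr(x,j^*a)-\gr(x,D_\infty)+\int\log|j-a|\,\mu.\]
Averaging over $|a|=1$ gives $\log^+|j(x)|\le-\gr(x,D_\infty)+p^{O(1)}$.

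Over any number field, the minimal regular model is obtained from the model of
\cite{DR} by resolving supersingular points. On it $j$ is a morphism to
$\PP^1$ whose polar divisor is the closure of $D_\infty$. So the finite parts
of $h(P)$ and $P\cdot D_\infty$ agree, and
\[h(P)\le P\cdot D_\infty+p^{O(1)}.\]

Let $c$ be a cusp, and apply \eqref{hodge} to $P-c$. The reduction graph at
$p$ has two vertices joined by edges of length at most $3$. The number
$-\Phi^2/\log p$ is an average of effective resistances from the vertex of $c$
in this graph, so it is at most $3$. Therefore
\[|P|^2=2P\cdot c+\omega\cdot P+\omega\cdot c+\Phi^2\ge2P\cdot c-3\log p,\]
and b) follows.
\end{pf}

\begin{pf}[Proof of c)]
Let $P$ correspond to the cyclic $M$-isogeny $E\to E'$, and put $a=j(E)$ and
$b=j(E')$. Then $h(b)\ll h(a)+\log p$. At an infinite place take
\[R_v=\tfrac12\min(1,|a|_v,|a-1728|_v).\]
As $j$ is unramified away from $0,1728,\infty$, it has an inverse through $P$
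even on the disk of radius $2R_v$. These places contribute $O(h(a)+1)$ to the
sum.

For the finite places let $F\in\Z[x,y]$ be the modular polynomial of level
$M$. Its degree $\psi$ in each variable, and the logarithms of its
coefficients, are at most $p^{O(1)}$ \cite{Cohen}. Since $E$ has no CM,
distinct cyclic subgroups of order $M$ have non-isomorphic quotients. Hence
$\Delta=\partial_yF(a,b)\ne0$. The coefficients of $F(a+t,b+u)$ are bounded by
$A_v=\max(1,|a|_v,|b|_v)^{2\psi}$.

Choose $\lambda$ with $|\lambda|_v=|\Delta|_v/A_v$. Then
$F(a+\lambda^2T,b+\lambda U)/\lambda\Delta$ has integral coefficients, has no
constant term, and has coefficient $1$ on $U$. So we can solve for $U$ as an
integral power series in $T$. The resulting map from the open disk of radius
$R_v=(|\Delta|_v/A_v)^2$ to the curve $F=0$ lifts to its normalization $X$,
and is the required inverse of $t_P$. By the product formula,
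\[\sum_{v\nmid\infty}n_v\log R_v^{-1}
=2\sum_{v\nmid\infty}n_v\log A_v+2\sum_{v\mid\infty}n_v\log|\Delta|_v
\le p^{O(1)}(h(a)+1).\]
Now apply b).
\end{pf}

\begin{pf}[Proof of d)]
Suppose first that $v$ is infinite. The canonical metric has translation
invariant curvature. So on the universal cover of $J^2$, with origin above
$(P,Q)$, the bundle of $nq$ has a nowhere vanishing section $e$ for which
$\log\|e\|$ is a hermitian form. Since $-H\le q\le H$,
\[\log\|e(z_1,z_2)\|\ll n\bigl(\rho\|z_1\|^2+\rho^{-1}\|z_2\|^2\bigr),\]
where $\|z\|$ is dual to the $L^2$ norm on holomorphic differentials on $X$. A
differential of norm $1$ has norm at most $1$ on the embedded disk of radius
$2R_v(P)$. Its integrals from $P$ within $D_v(P)$ are therefore $O(1)$. Thus
$\|z_1\|\ll1$ on $D_v(P)$, and likewise $\|z_2\|\ll1$ on $D_v(Q)$.

Now let $v$ be finite. After enlarging the polydisk slightly and extending
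$K_v$, we may assume that its radii lie in the value group and that $J$ has
semistable reduction. The polydisk is then the generic fiber of the formal
affine plane. By the N\'eron property for smooth formal schemes \cite{BS}, its
map to $J^2$ extends to the formal completion of the N\'eron model. The
reduction of this map is constant, because every map from an affine space to a
semiabelian variety is constant. So the image lies in a single formal fiber.

Extend the bundle of $nq$ to the N\'eron model, and let $e$ generate it at the
corresponding closed point. By N\'eron's theorem \cite[Ch.~11, \S5]{Lang}, the
canonical metric differs from the model metric by a constant on each
component. By semistability this remains true after any finite extension of
$K_v$. Hence $\|e\|_v$ is constant on the formal fiber.
\end{pf}

\end{document}
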